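\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Nodal solutions to supercritical Yamabe-type equations]{Infinitely many nodal solutions to supercritical Yamabe-type equations for generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of dimension $m\geq3$, orientable if $m=3$, and let $a,b,c\in\mathcal{C}^\infty(M)$ with $a,c>0$. Fix any exponent $p$ with $\frac{2m}{m-2}<p<\frac{2(m-1)}{m-3}$. We prove that the equation
\[
-\dv_g(a\nabla_g u)+bu=c|u|^{p-2}u\quad\text{on }M
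\]
has infinitely many classical nodal solutions for a $\mathcal{C}^\infty$-generic metric $g$ among those which make the left-hand side coercive. In dimension three this covers every supercritical exponent. No symmetry is assumed, and the equation contains no small parameter. The solutions can be chosen to concentrate along any simple closed geodesic of an explicit conformal metric.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\geq3$. This paper deals with the Yamabe-type equation
\begin{equation}
L_gu:=-\dv_g(a\nabla_gu)+bu=c|u|^{p-2}u,\qquad u\in\mathcal{C}^2(M), \tag{$\wp_g$}\label{P}
\end{equation}
where $a,b,c\in\mathcal{C}^\infty(M)$, $a,c>0$ and $p>2$. We write $2^*_d:=\frac{2d}{d-2}$ for the critical Sobolev exponent in dimension $d\geq3$, and $2^*_2:=\infty$. A solution is called \emph{nodal} if it changes sign.

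For $p<2^*_m$ the symmetric mountain pass theorem gives infinitely many solutions. The case $p=2^*_m$ contains the Yamabe problem, and there compactness fails. Ding \cite{di} recovered it on the round sphere by means of symmetries. Clapp and Fern\'andez \cite{cf} showed that, for coercive $L_g$, the critical equation has infinitely many nodal solutions whenever the data are invariant under a compact group whose orbits all have positive dimension and codimension. By a theorem of Hebey and Vaugon \cite{hv}, such a group restores compactness for every $p$ below the \emph{second critical exponent} $2^*_{m-1}$. So, in the presence of these symmetries, variational methods still work in the supercritical range
\begin{equation}
2^*_m<p<2^*_{m-1}. \label{range}
\end{equation}
The exponent $2^*_{m-1}$ is also a threshold for the Dirichlet problem in Euclidean domains; see Passaseo \cite{pa} and del Pino, Musso and Pacard \cite{dmp}.

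The known results on supercritical equations on closed manifolds are essentially of two kinds. Those of the first kind lower the dimension by using a group action, a warped product, a harmonic morphism or an isoparametric function; see \cite{cgm,fpp,gmp} and, for domains, the survey \cite{cp}. Those of the second kind are perturbative. Micheletti, Pistoia and V\'etois \cite{mpv} found solutions which blow up at a point as $p\to2^*_m$. D\'avila, Pistoia and Vaira \cite{dpv} found solutions which concentrate along a nondegenerate closed geodesic as $p\to2^*_{m-1}$, under a curvature condition, and Deng, Musso and Pistoia \cite{demp} treated the higher critical exponents. To our knowledge, no result gives infinitely many classical solutions on a closed manifold, for a fixed supercritical exponent, unless the dimension can be lowered.

We shall show that symmetries are not needed for a generic metric, throughout the range \eqref{range}. Fix $M,a,b,c$. Let $\mathfrak{M}$ be the set of smooth metrics $g$ for which $L_g$ is coercive on $H^1(M)$, with the $\mathcal{C}^\infty$-topology. It is open in the space of all metrics, so it is a Baire space, and it contains every metric if $b>0$. A solution $u$ is \emph{nondegenerate} if $L_g-(p-1)c|u|^{p-2}$ has trivial kernel.

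\begin{theorem}\label{main1}
Let $p$ satisfy \eqref{range}, and assume that $M$ is orientable if $m=3$. There is a residual subset $\mathfrak{R}$ of $\mathfrak{M}$ such that, for every $g\in\mathfrak{R}$, problem \eqref{P} has a sequence of nondegenerate nodal solutions with
\begin{equation}
\max_Mu_j\to\infty,\qquad\min_Mu_j\to-\infty,\qquad\int_Mc|u_j|^p\,dV_g\to\infty. \label{large}
\end{equation}
Moreover, for each $k\in\mathbb{N}$, there are at least $k$ pairs $\pm u$ of nodal solutions for all $g$ in an open and dense subset of $\mathfrak{M}$.
\end{theorem}

In dimension three \eqref{range} imposes no upper bound. Set $\Delta_g:=-\dv_g\nabla_g$. Intersecting countably many residual sets we get, for instance, the following statement.

\begin{corollary}
Let $M$ be a closed orientable $3$-manifold and $\lambda>0$. For a generic metric $g$ on $M$, the equation $\Delta_gu+\lambda u=|u|^{p-2}u$ has infinitely many classical nodal solutions for every rational $p>6$.
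\end{corollary}

We can also say where solutions concentrate. Consider the conformal metric
\begin{equation}
\hat g:=\left(a^p/c^2\right)^{\frac{2}{(m-2)p-2m}}g, \label{ghat}
\end{equation}
which equals $g$ if $a=c=1$. Let $\mathfrak{m}_u$ be the probability measure proportional to $c|u|^pdV_g$. For a simple closed geodesic $\gamma$ of $\hat g$, let $\mathfrak{m}_\gamma$ be its normalized $\hat g$-arclength.

\begin{theorem}\label{main2}
The set $\mathfrak{R}$ may be chosen so that, for every $g\in\mathfrak{R}$ and every simple closed geodesic $\gamma$ of $\hat g$, there are nondegenerate solutions $u_j$ to \eqref{P} which satisfy \eqref{large} and $\mathfrak{m}_{u_j}\rightharpoonup\mathfrak{m}_\gamma$.
\end{theorem}

Genericity is used in an essential way, and we obtain no information on an individually prescribed metric. The method does not cover $p=2^*_m$ or $p\geq2^*_{m-1}$.

The solutions are not made of bubbles. They consist of many thin strands of alternating sign, which wind helically along a two-dimensional torus around $\gamma$. Each strand tends to shorten, while adjacent strands repel each other, and these effects balance at a definite pitch. We construct such a configuration to every order in the thickness of the strands. Instead of inverting the linearized operator, which may have many small eigenvalues, we then absorb the error in a small change of the metric.

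Several ingredients have antecedents. The leading order is computed by Whitham's method of the averaged Lagrangian \cite{wh}. Rapidly oscillating solutions along curves appear in \cite{mmm}, chains of bumps of alternating sign in \cite{acp}, and screw-invariant nodal solutions of the Schr\"odinger equation in $\R^3$ in \cite{akw}. The final Baire argument follows the scheme used for minimal hypersurfaces by Irie, Marques and Neves \cite{imn}.

In Section \ref{sec:main} we derive Theorems \ref{main1} and \ref{main2} from three auxiliary theorems. Section \ref{sec:limit} provides the cross section of the strands, and Section \ref{sec:tori} the tori. Approximate solutions are built in Section \ref{sec:approx}. They are turned into exact and nondegenerate ones in Section \ref{sec:exact}.

\section{Proof of the main results}\label{sec:main}

From now on we assume \eqref{range} and set
\[
f(u):=|u|^{p-2}u,\qquad N:=m-2,\qquad\alpha:=\frac{2}{p-2},\qquad\sigma:=\frac{2p}{p-2}-N.
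\]
Then $\sigma=2\alpha+2-N=p\alpha-N$, and \eqref{range} is equivalent to $1<\sigma<2$.

Replacing $(g,a,b,c)$ by $(\varphi^2g,\varphi^{2-m}a,\varphi^{-m}b,\varphi^{-m}c)$, with $\varphi>0$ smooth, does not affect the solutions, their nondegeneracy, the coercivity or the measure $c|u|^pdV_g$. Choosing $\varphi^2g=\hat g$, we may and shall assume that $c=a^{p/2}$, so that $\hat g=g$. Then $v:=\sqrt a\,u$ satisfies
\begin{equation}
L_gu-cf(u)=\sqrt a\,\big(\Delta_gv+b_gv-f(v)\big),\qquad b_g:=\frac ba-\frac{\Delta_g\sqrt a}{\sqrt a}. \label{normal}
\end{equation}

\begin{definition}
A striped torus is a pair $(\Sigma,\Phi)$, where $\Sigma\subset M$ is an embedded oriented $2$-torus and $\Phi:\Sigma\to\R/2\pi\Z$ is a smooth submersion. We set $\kappa:=|d\Phi|_g$ and
\[
\mathcal{A}_g(\Sigma,\Phi):=\int_\Sigma\kappa^\sigma\,dA_g.
\]
The pair is $g$-stationary if it is a critical point of $\mathcal{A}_g$ with respect to variations of both $\Sigma$ and $\Phi$. We write $\mathfrak{m}_\Sigma$ for the probability measure proportional to $\kappa^\sigma dA_g$.
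\end{definition}

\begin{theorem}[Stationary tori]\label{thm:tori}
Let $\gamma$ be a simple closed geodesic of $g$, and let $M$ be orientable if $m=3$. There exist metrics $g_j\to g$ in $\mathcal{C}^\infty$ and $g_j$-stationary striped tori $(\Sigma_j,\Phi_j)$ such that $\mathfrak{m}_{\Sigma_j}\rightharpoonup\mathfrak{m}_\gamma$.
\end{theorem}

\begin{theorem}[Striped solutions]\label{thm:sol}
Let $g\in\mathfrak{M}$, let $(\Sigma,\Phi)$ be $g$-stationary and let $l\in\mathbb{N}$. For large $k\in\mathbb{N}$ there exist smooth metrics $g_k'$ and solutions $u_k$ to $(\wp_{g_k'})$ such that $g'_k\to g$ in $\mathcal{C}^l$, $\max u_k\to\infty$, $\min u_k\to-\infty$, and $k^{-\sigma}c|u_k|^pdV_{g'_k}$ converges weakly to a positive multiple of $\mathfrak{m}_\Sigma$.
\end{theorem}

\begin{theorem}[Nondegeneracy]\label{thm:nondeg}
Let $u$ solve \eqref{P}. Assume that $u>0$, $du\neq0$ and $cf(u)\neq bu$ at some point. Then $(g,u)$ is a limit in $\mathcal{C}^\infty\times\mathcal{C}^2$ of pairs $(g',u')$ such that $u'$ is a nondegenerate solution to $(\wp_{g'})$.
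\end{theorem}

We also need the following fact, a weak form of a theorem of Rademacher \cite{ra}.

\begin{lemma}\label{lem:simple}
The metrics which have a simple closed geodesic are $\mathcal{C}^\infty$-dense.
\end{lemma}

\begin{proof}
Every metric $g$ has a prime closed geodesic \cite{lf}. It has finitely many multiple points, and the branches through each of them have distinct tangent lines. As $m\geq3$, we may replace these branches near the multiple points by nearby, pairwise disjoint, geodesic arcs. Interpolation gives an embedded closed curve whose curvature vector is $\mathcal{C}^\infty$-small and is supported at a fixed distance from the former multiple points. This curve is a geodesic of $e^{2\psi}g$, where $\psi$ is a small function which vanishes on the curve and whose gradient there is the curvature vector.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{main1} and \ref{main2}}]
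Fix a countable basis for the weak topology on the space $\mathcal{P}$ of probability measures on $M$, which contains $\mathcal{P}$ itself. For $\mathcal{V}$ in this basis and $j\in\mathbb{N}$, let $\mathcal{O}(\mathcal{V},j)$ be the set of $g\in\mathfrak{M}$ for which \eqref{P} has a nondegenerate solution with
\[
\max u>j,\qquad\min u<-j,\qquad\int_Mc|u|^pdV_g>j,\qquad\mathfrak{m}_u\in\mathcal{V}.
\]
This set is open, by the implicit function theorem applied to $u-L_g^{-1}(cf(u))$ in $\mathcal{C}^0(M)$. So its boundary is nowhere dense. Let $\mathfrak{R}$ be the complement in $\mathfrak{M}$ of the union of all these boundaries.

Suppose that $g\in\mathfrak{M}$ has a simple closed geodesic with $\mathfrak{m}_\gamma\in\mathcal{V}$. A nodal solution with a large enough maximum satisfies the hypothesis of Theorem \ref{thm:nondeg}. Hence, Theorems \ref{thm:tori}, \ref{thm:sol} and \ref{thm:nondeg}, applied in this order, show that $g$ lies in the closure of $\mathcal{O}(\mathcal{V},j)$ for every $j$. If $g\in\mathfrak{R}$, it follows that $g\in\mathcal{O}(\mathcal{V},j)$. This proves Theorem \ref{main2}.

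By Lemma \ref{lem:simple}, each $\mathcal{O}(\mathcal{P},j)$ is dense in $\mathfrak{M}$, so it contains $\mathfrak{R}$. This gives \eqref{large}. Finally, the metrics with at least $k$ pairs of nondegenerate nodal solutions form an open set which contains $\mathfrak{R}$.
\end{proof}

\section{The limit problem}\label{sec:limit}

Let $\Omega:=(-\frac\pi2,\frac\pi2)\times\R^N$. We write its points as $(x,y)$, and set $r:=|y|$. As $\dim\Omega=m-1$, the problem
\begin{equation}
-\Delta U=U^{p-1},\qquad U>0,\qquad U\in H^1_0(\Omega), \label{slab}
\end{equation}
is subcritical. Here $\Delta$ is the Euclidean Laplacian. We need a solution which is nondegenerate modulo translations. As in the planar results \cite{dgp,lin}, we use the Pohozaev identity for the linearized equation. The study of nodal lines made there is replaced by total positivity.

A function is \emph{symmetric} if it depends only on $(|x|,r)$. We then regard it as a function on $Q:=(0,\frac\pi2)\times(0,\infty)$. We call it \emph{monotone} if it is nonnegative and nonincreasing in each variable, and we choose the representative which equals its limit from the upper right. For monotone $v,w$ we write $v\prec w$ if
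\[
v(\xi\wedge\eta)\,w(\xi\vee\eta)\geq v(\xi)\,w(\eta)\qquad\forall\xi,\eta\in Q,
\]
where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum. This relation passes to a.e.\ limits. If $v\prec w$ and $w>0$, then $v/w$ is nonincreasing in each variable.

\begin{lemma}\label{lem:order}
Let $w\prec w$ be bounded, $\lambda>0$, and $\mathcal{H}:=-\Delta-\lambda w^{p-2}$ on $\Omega$ with Dirichlet conditions. Then $e^{-t\mathcal{H}}$ preserves the class of monotone $L^2$ functions and the relation $\prec$. If $\mathcal{H}$ has a positive eigenfunction $\varphi\in H^1_0(\Omega)$, then $\varphi$ is monotone and $\varphi\prec\varphi$.
\end{lemma}

\begin{proof}
By the Trotter formula, it suffices to prove the first claim for $e^{t\Delta}$ and for multiplication by $\exp(t\lambda w^{p-2})$. Both preserve monotonicity.

Let $A,B,C,D$ be the values of $w^{p-2}$ at $\xi\wedge\eta,\xi,\eta,\xi\vee\eta$. Then $A\geq B,C$ and $AD\geq BC$. Hence $A(A+D-B-C)\geq(A-B)(A-C)\geq0$, and so $A+D\geq B+C$. This settles the multiplication.

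On symmetric functions the kernel $K$ of $e^{t\Delta}$ is the product of the transition densities of two one-dimensional diffusions. These are totally positive \cite{km}, so
\[
K(\xi,\xi')K(\eta,\eta')\leq K(\xi\wedge\eta,\xi'\wedge\eta')\,K(\xi\vee\eta,\xi'\vee\eta').
\]
The four functions theorem \cite[Theorem 2.1]{kr} says that, if nonnegative functions satisfy $f_1(\xi')f_2(\eta')\leq f_3(\xi'\wedge\eta')f_4(\xi'\vee\eta')$, then $\int f_1\int f_2\leq\int f_3\int f_4$ for any product measure. Apply it to $K(\xi,\cdot)v_1$, $K(\eta,\cdot)v_2$, $K(\xi\wedge\eta,\cdot)v_1$ and $K(\xi\vee\eta,\cdot)v_2$, where $v_1\prec v_2$. We obtain $e^{t\Delta}v_1\prec e^{t\Delta}v_2$.

Finally, $\varphi$ is the ground state of $\mathcal{H}$. So it is a limit of positive multiples of $e^{-t\mathcal{H}}(e^{-r^2}\cos x)$ as $t\to\infty$.
\end{proof}

\begin{proposition}\label{prop:slab}
Problem \eqref{slab} has a symmetric solution $U$, with $U_x<0$ for $x>0$ and $U_r<0$ for $r>0$, such that $\mathcal{L}:=-\Delta-f'(U)$ has no nontrivial symmetric kernel in $H^1_0(\Omega)$. For every $\delta\in(0,1)$,
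\begin{equation}
C_\delta^{-1}e^{-(1+\delta)r}\cos x\leq U\leq C_\delta e^{-(1-\delta)r}. \label{decay}
\end{equation}
\end{proposition}

\begin{proof}
\textsc{Step 1.} \emph{Existence.} Let $\mathcal{K}$ be the set of monotone $w\in H^1_0(\Omega)\smallsetminus\{0\}$ with $w\prec w$. We minimize $S(w):=|\nabla w|_2^2/|w|_p^2$ on $\mathcal{K}$.

On a bounded subset of $\mathcal{K}$ we have $\int w(x,y)^2dx\leq C|y|^{-N}$. By interpolation, the $L^p$ norms on unit cells $Z$ tend uniformly to zero at infinity. Summing the inequalities $|w|^p_{L^p(Z)}\leq C|w|_{L^p(Z)}^{p-2}\|w\|^2_{H^1(Z)}$, we see that such a subset is precompact in $L^p(\Omega)$. So there is a minimizer $U\in\mathcal{K}$.

For $0\leq V\in L^{p/(p-2)}(\Omega)$, $V\neq0$, let $\lambda(V)$ be the first Dirichlet eigenvalue of $-\Delta\varphi=\lambda V\varphi$. It is attained and it depends continuously on $V$. Take $V_t:=(e^{t\Delta}U)^{p-2}$. By Lemma \ref{lem:order}, its first eigenfunction $\varphi_t$ belongs to $\mathcal{K}$. H\"older's inequality gives $S(U)\leq S(\varphi_t)\leq\lambda(V_t)|V_t|_{p/(p-2)}$. Letting $t\to0$ we get $|\nabla U|_2^2\leq\lambda(U^{p-2})\int U^p$. Thus $U$ is a first eigenfunction for the weight $U^{p-2}$, and a multiple of it, still called $U$, solves \eqref{slab}.

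By elliptic regularity, $U$ is a classical solution which vanishes at infinity. The strong maximum principle gives the strict monotonicity. For large $r$, the functions $e^{-(1+\delta)r}\cos x$ and $e^{-(1-\delta)r}\cos((1-\frac\delta2)x)$ are barriers, which yields \eqref{decay}.

\textsc{Step 2.} \emph{$\mathcal{L}$ has exactly one negative eigenvalue on symmetric functions.} Set $h:=\log U$. As $U\prec U$, we have $\zeta:=h_{xr}\geq0$. Differentiating $-\Delta h-|\nabla h|^2=e^{(p-2)h}$ we obtain
\[
-\Delta\zeta-2\nabla h\cdot\nabla\zeta+q\,\zeta=(p-2)^2U^{p-2}h_xh_r>0\quad\text{in }Q,
\]
with $q$ smooth in $Q$. This is impossible at a zero of $\zeta$, so $\zeta>0$ in $Q$.

Let $\eta$ be smooth with compact support in $[0,\frac\pi2)\times[0,\infty)$, with $\eta_x=0$ near $x=0$ and $\eta_r=0$ near $r=0$. The strict inequalities for $h_x$, $h_r$ and $h_{xr}$ imply that $Ue^{t\eta}\in\mathcal{K}$ for small $|t|$. Hence $S''(U)[U\eta,U\eta]\geq0$. The functions $U\eta$ are dense in the symmetric subspace of $H^1_0(\Omega)$. It follows that $\langle\mathcal{L}\varphi,\varphi\rangle\geq0$ for all symmetric $\varphi$ with $\int U^{p-1}\varphi=0$. Since $\mathcal{L}U=-(p-2)U^{p-1}$, the claim follows.

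\textsc{Step 3.} \emph{The symmetric kernel is trivial.} Suppose that it is not. Let $\varphi_1>0$ be the first eigenfunction of $\mathcal{L}$, with eigenvalue $\lambda_1<0$. By Lemma \ref{lem:order}, $\varphi_1\prec\varphi_1$. So $1_R\varphi_1\prec\varphi_1$ for every rectangle $R=(0,x_0)\times(0,r_0)$. The functions $1_R\varphi_1$ span a dense subspace of the symmetric $L^2$ functions, so one of them has a nonzero projection $\varphi$ onto the kernel. By Step 2,
\[
e^{-t\mathcal{L}}(1_R\varphi_1)=Ce^{-t\lambda_1}\varphi_1+\varphi+o(1)\quad\text{in }L^2\text{ as }t\to\infty.
\]
Lemma \ref{lem:order} then shows that $G:=\varphi/\varphi_1$ is nonincreasing in each variable. By Hopf's lemma it has a boundary value $G_0(r):=G(\frac\pi2,r)$, which is nonincreasing and satisfies $G_0\leq G$.

Test $\mathcal{L}\varphi=0$ with $U$, and with $xU_x+rU_r+\alpha U$, which is annihilated by $\mathcal{L}$. This gives
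\begin{equation}
\int_\Omega U^{p-1}\varphi_1G=0,\qquad\int_{\R^N}G_0\,w_0\,dy=0,\qquad w_0:=(U_x\,\partial_x\varphi_1)(\tfrac\pi2,\cdot)>0. \label{poho}
\end{equation}
Set $w_1:=\int_0^{\pi/2}U^{p-1}\varphi_1\,dx$. Then
\[
\frac{w_1}{w_0}(r)=\int_0^{\pi/2}U^{p-2}(x,r)\,\frac{U(x,r)}{|U_x(\frac\pi2,r)|}\,\frac{\varphi_1(x,r)}{|\partial_x\varphi_1(\frac\pi2,r)|}\,dx.
\]
As $U\prec U$, the ratio $U(x,r)/U(x',r)$ is nonincreasing in $r$ for $x<x'$, and the same holds for $\varphi_1$. Letting $x'\to\frac\pi2$ we see that both quotients in the integral are nonincreasing in $r$. So $w_1/w_0$ is bounded and strictly decreasing.

If $G_0\not\equiv0$, then by \eqref{poho} it changes sign at some $r_1$, and
\[
0<\int_{\R^N}G_0w_0\Big(\frac{w_1}{w_0}-\frac{w_1}{w_0}(r_1)\Big)dy=\int_{\R^N}G_0w_1\,dy\leq\frac12\int_\Omega U^{p-1}\varphi_1G=0,
\]
which is absurd. So $G_0\equiv0$ and $G\geq0$. Now \eqref{poho} gives $\varphi=0$, a contradiction.
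\end{proof}

Extend $U$ to $\R\times\R^N$ by odd reflections. It solves $-\Delta U=f(U)$ and it is \emph{antiperiodic}, i.e., $U(x+\pi,y)=-U(x,y)$.

As $f$ need not be smooth at $0$, we work with limited regularity in $x$. Fix $0<\mu<\min\{1,p-2\}$. For $i=0,2$, let $\mathcal{W}_i$ be the space of antiperiodic functions $\psi$, smooth where $\cos x\neq0$, such that
\begin{equation}
\|D\psi\|_{\mathcal{C}^{i,\mu}(\R\times B_1(y))}\leq C_{D,\delta}\,e^{-(1-\delta)|y|} \label{class}
\end{equation}
for every $\delta>0$ and every derivative $D$ with respect to $y$, of any order $\geq0$.

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item[(a)] $U,U_x\in\mathcal{W}_2$. If $V_1,\dots,V_j\in\mathcal{W}_2$ vanish where $\cos x=0$, then $V_i/U=O(e^{\delta|y|})$ for every $\delta>0$, and $f(U)\prod_i(V_i/U)\in\mathcal{W}_0$.
\item[(b)] If $R\in\mathcal{W}_0$ is $L^2$-orthogonal, over a period, to $U_x,U_{y_1},\dots,U_{y_N}$, then $\mathcal{L}\psi=R$ has a unique solution $\psi\in\mathcal{W}_2$ with the same orthogonality.
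\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $U=H\cos x$. By \eqref{decay}, $H\geq C_\delta^{-1}e^{-(1+\delta)|y|}$. Dividing a function which vanishes on $\{\cos x=0\}$ by $\cos x$ costs one derivative. Suppose that $U$ satisfies \eqref{class}, with $i=2$, for all $D$ of order $\leq l$. For $l=0$ this follows from Schauder estimates. Then $f(U)=f(\cos x)H^{p-1}$ satisfies \eqref{class}, with $i=0$, for all $D$ of order $\leq l+1$, and Schauder estimates close the induction. Similarly, $f'(U)U_x=f'(\cos x)H^{p-2}U_x\in\mathcal{W}_0$, so $U_x\in\mathcal{W}_2$. The other claims follow by writing $V_i/U=(V_i/\cos x)/H$.

(b) On antiperiodic functions $-\partial_x^2\geq1$, and $f'(U)\to0$ as $|y|\to\infty$. So $\mathcal{L}$ is self-adjoint and Fredholm. Let $\varphi$ lie in its kernel.

If $\varphi$ is odd in $x$, it solves the Dirichlet problem in $(0,\pi)\times\R^N$. There $-U_x$ is a positive eigenfunction, so $\varphi$ is a multiple of $U_x$. If $\varphi$ is even in $x$, it solves the Dirichlet problem in $\Omega$, and we may assume that it is orthogonal to all $U_{y_i}$. For a unit vector $e\in\R^N$, the function $-\partial_eU$ is a positive eigenfunction in $\Omega\cap\{y\cdot e>0\}$. So the odd part of $\varphi$ under the reflection in $e^\perp$ is a multiple of $\partial_eU$, hence zero. Thus $\varphi$ is symmetric, and it vanishes by Proposition \ref{prop:slab}.

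We obtain a unique solution $\psi\in H^2$. Agmon's weighted estimate gives $e^{(1-\delta)|y|}\psi\in L^2$ for every $\delta\in(0,1)$. Schauder estimates, applied to the equation and to its $y$-derivatives, give $\psi\in\mathcal{W}_2$.
\end{proof}

\section{Stationary tori}\label{sec:tori}

Let $(\Sigma,\Phi)$ be a striped torus with normal bundle $\nu$. Under a normal displacement $\delta Y$ and a change of phase $\delta\Phi$, the first variation has the form
\begin{equation}
\delta\mathcal{A}_g=\int_\Sigma\delta\Phi\;T_g+\int_\Sigma K_g\cdot\delta Y\,dA_g, \label{firstvar}
\end{equation}
where $K_g$ is a section of $\nu$, $T_g=-\sigma\,dF_g$ and $F_g:=\kappa^{\sigma-2}*d\Phi$. We call a symmetric tensor $h$ on $M$ \emph{admissible} if $h(Y,\cdot)=0$ along $\Sigma$ for all $Y\in\nu$. A metric $g'$ is admissible if $g'-g$ is. All admissible metrics have the same normal bundle, with the same fiber metric.

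\begin{lemma}\label{lem:control}
For every small $1$-form $\eta$ on $\Sigma$ and every section $\xi$ of $\nu$ there are admissible metrics $g_\eta$ and $g^\xi$, which depend smoothly on $\eta$ and $\xi$ and equal $g$ when these vanish, such that
\[
T_{g_\eta}=T_g-\sigma\,d\eta,\qquad T_{g^\xi}=T_g,\qquad K_{g^\xi}=K_g+\xi.
\]
Consequently, the derivative of $g'\mapsto(T_{g'},K_{g'})$ at $g$ maps the admissible tensors onto the pairs $(T,K)$ with $\int_\Sigma T=0$.
\end{lemma}

\begin{proof}
The induced metric is $\kappa^{-2}d\Phi^2+\kappa^{2-2\sigma}F_g^2$. The metric $\kappa^{-2}d\Phi^2+\kappa^{2-2\sigma}(F_g+\eta)^2$ has the same $\kappa$, and its form $F$ is $F_g+\eta$. To define $g_\eta$, extend the difference of these two tensors by the normal projection and a cut-off function $\chi$, and add it to $g$.

Replacing $g$ by $e^{2\psi}g$ multiplies $\kappa^\sigma dA$ by $e^{(2-\sigma)\psi}$. So we may take $g^\xi:=e^{2\psi}g$, where $\psi(\exp_zY):=\chi\,(2-\sigma)^{-1}\kappa^{-\sigma}\xi\cdot Y$ for $z\in\Sigma$ and $Y\in\nu_z$.
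\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
\textsc{Step 1.} \emph{The holonomy.} Parametrize $\gamma$ by arclength $t\in\R/\ell\Z$. Its normal holonomy lies in $O(m-1)$, and in $SO(2)$ if $m=3$. So it acts as a rotation on some plane. Hence the normal bundle of $\gamma$ is an orthogonal sum $E\oplus E'$ of parallel subbundles, where $E$ has a periodic orthonormal frame with $\nabla_te_1=\omega e_2$ and $\nabla_te_2=-\omega e_1$ for a constant $\omega$. In Fermi coordinates $(t,Y)$,
\begin{equation}
g=dt^2+|\nabla Y|^2+O(|Y|^2), \label{fermi}
\end{equation}
where $\nabla Y$ is the covariant differential. Adding $2\delta\,dt\,(Y_1dY_2-Y_2dY_1)$ to $g$ near $\gamma$ preserves this form. It replaces $\omega$ by $\omega+\delta$ and leaves the holonomy $P$ of $E'$ unchanged. So we may assume that
\begin{equation}
\operatorname{dist}\big(e^{in\omega\ell},\{1\}\cup\operatorname{spec}P\big)\geq C^{-1}n^{-2}\qquad\forall n\in\Z\smallsetminus\{0\}, \label{dioph}
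\end{equation}
because this holds for almost every $\omega$. Set $e:=\cos\theta\,e_1+\sin\theta\,e_2$ and $e':=\partial_\theta e$. Note that $(\nabla_t-\omega\partial_\theta)e=0$.

\textsc{Step 2.} \emph{The equation.} Let $\rho>0$ be small, with $\ell/\rho\in2\pi\Z$. We look for tori
\[
\Sigma=\{\exp_{\gamma(t)}(\rho\,C(t,\theta)):t\in\R/\ell\Z,\ \theta\in\R/2\pi\Z\},\qquad\Phi=\theta-t/\rho,
\]
where $C$ is normal to $\gamma$. We use the metric $e^{2\beta/(2-\sigma)}g$, where $\beta=\beta_0(t)+\beta_1(t)\cdot Y$ near $\gamma$ and $\beta$ is cut off at a fixed distance from $\gamma$. The unknowns $C,\beta_0,\beta_1$ will be polynomials in $\rho$ with smooth coefficients.

The vector $\partial_t+\rho^{-1}\partial_\theta$ is tangent to the level curves of $\Phi$, and $\kappa$ is its length divided by the area density. Using \eqref{fermi} we obtain $\mathcal{A}=\rho^{1-\sigma}\iint e^\beta\Lambda\,dt\,d\theta$, with
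\begin{align*}
\Lambda&=\big(1+|C_\theta+\rho\nabla_tC|^2\big)^{\sigma/2}\big(|C_\theta|^2+\rho^2|C_\theta\wedge\nabla_tC|^2\big)^{(1-\sigma)/2}+O(\rho^2)\\
&=W(s)+\rho B(s)\,C_\theta\cdot\nabla_tC+O(\rho^2).
\end{align*}
Here $s:=|C_\theta|$, $W(s):=(1+s^2)^{\sigma/2}s^{1-\sigma}$ and $B(s):=\sigma W(s)/(1+s^2)$. Each remainder is $\rho^2$ times a smooth function of $(\rho,t,C,C_\theta,\nabla_tC)$. Since $\sigma>1$, we may define $s_0:=\sqrt{\sigma-1}$. Then $W'/W=(s^2-s_0^2)/(s+s^3)$, so
\[
W'(s_0)=0,\qquad W''(s_0)>0,\qquad B(s_0)=W(s_0)=:W_0.
\]
We shall always have
\begin{equation}
C=s_0e+O(\rho),\qquad\beta_0,\beta_1=O(\rho). \label{ansatz}
\end{equation}
Write the first variation of $\iint e^\beta\Lambda$ with respect to $C$ as $-\iint e^\beta\mathcal{E}\cdot\delta C$. Under \eqref{ansatz},
\begin{equation}
\mathcal{E}=\partial_\theta\Big(H\frac{C_\theta}{s}\Big)+\rho W_0\big(2\nabla_tC_\theta+\beta_0'C_\theta-\beta_1\big)+\rho^2\mathcal{E}_2, \label{EL}
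\end{equation}
where $H:=W'(s)+\rho B'(s)\,C_\theta\cdot\nabla_tC$, and $\mathcal{E}_2$ is a smooth function of $\rho$, $t$ and the $2$-jets of $C$, $(s-s_0)/\rho$, $\beta_0$ and $\beta_1$. The functional is invariant under translations in $\theta$, so
\begin{equation}
\iint e^\beta\,\mathcal{E}\cdot C_\theta\,dt\,d\theta=0. \label{noether}
\end{equation}

\textsc{Step 3.} \emph{Solution to every order.} Start with $\beta=0$ and $C=(s_0+\rho s_1)e$, where the constant $s_1$ is chosen so that
\begin{equation}
H=-2\rho W_0s_0\omega+O(\rho^2). \label{hoop}
\end{equation}
Then $\mathcal{E}=O(\rho^2)$. Assume inductively that \eqref{ansatz} and \eqref{hoop} hold, and that $\mathcal{E}=\rho^jG+O(\rho^{j+1})$ with $j\geq2$. We add $\rho^{j-1}\dot\beta_i$ to $\beta_i$, and $\rho^{j-1}w+\rho^j\xi e$ to $C$, where $\xi$ is a function and $e'\cdot w_\theta=0$.

The last condition implies that $s$ changes only at order $\rho^j$, by $\xi$ plus a term determined by $w$. So $H$ changes by $\rho^j\lambda+O(\rho^{j+1})$. As $W''(s_0)\neq0$, the function $\lambda(t,\theta)$ can be prescribed at will through $\xi$, whatever $w$ is. The unit vector $C_\theta/s$ changes by $\rho^{j-1}w_\theta/s_0+O(\rho^j)$, and $\mathcal{E}_2$ changes by $O(\rho^{j-1})$. Thus \eqref{ansatz} and \eqref{hoop} are preserved and, by \eqref{EL}, the coefficient of $\rho^j$ in $\mathcal{E}$ becomes
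\begin{equation}
G-W_0\dot\beta_1+W_0s_0\dot\beta_0'\,e'+(\lambda_\theta e'-\lambda e)+2W_0(\nabla_t-\omega\partial_\theta)w_\theta. \label{coef}
\end{equation}

We choose the unknowns in \eqref{coef} from left to right. A bar denotes the mean in $\theta$. Take $\dot\beta_1:=\overline G/W_0$. By \eqref{noether}, $\iint G\cdot e'=0$. So there is a periodic $\dot\beta_0$ with $W_0s_0\dot\beta_0'=-\overline{G\cdot e'}$. The sum $G_1$ of the first three terms then satisfies $\overline{G_1}=0$ and $\overline{G_1\cdot e'}=0$. Next, choose $\lambda$ with $\lambda_\theta=-G_1\cdot e'$ and $\overline\lambda=\overline{G_1\cdot e}$.

The sum of the first four terms is now $qe+G'$, where $\overline q=0$ and $G'$ takes values in $E'$. This sum has mean zero, because the fourth term is $\partial_\theta(\lambda e')$. Hence $\overline{G'}=0$, and $q$ contains only Fourier modes $e^{in\theta}$ with $|n|\geq2$. By \eqref{dioph}, the equations
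\[
2W_0(\partial_t-\omega\partial_\theta)\tilde q=-q,\qquad2W_0(\nabla_t-\omega\partial_\theta)\tilde G=-G'
\]
can be solved mode by mode, and the solutions are smooth. The field $\tilde qe+\tilde G$ has mean zero and is orthogonal to $e'$, so we may take it as $w_\theta$. Then \eqref{coef} vanishes, which completes the induction.

\textsc{Step 4.} \emph{Conclusion.} Fix $l\in\mathbb{N}$. For any $j$, Step 3 gives embedded striped tori $(\Sigma_\rho,\Phi_\rho)$ and metrics $g_\rho\to g$ in $\mathcal{C}^\infty$, such that $\mathcal{E}$ and its derivatives in $(t,\theta)$ are $O(\rho^j)$.

A variation $\delta C$ induces a displacement field $\Xi$ along $\Sigma_\rho$. It is equivalent to the variation $(\delta\Phi,\delta Y)=(-d\Phi(\Xi^\top),\Xi^\perp)$, and $\delta C\mapsto(\delta\Phi,\delta Y)$ is a bundle isomorphism. The derivatives of any fixed order of this isomorphism, of its inverse, of $\kappa^{\pm1}$, and of the Fermi coordinates and cut-off functions in the $\rho^2$-neighborhood of $\Sigma_\rho$, are bounded by powers of $1/\rho$ with exponents independent of $j$.

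So $T_{g_\rho}$ and $K_{g_\rho}$ are $O(\rho^{j-d})$ in any fixed $\mathcal{C}^i$-norm, with $d$ independent of $j$. The same is true of a primitive of the exact form $T_{g_\rho}$, taken on the fixed $(t,\theta)$-torus. We use the explicit formulas in Lemma \ref{lem:control} to cancel first $T$ and then $K$. This changes the metric by $O(\rho^{j-d'})$ in $\mathcal{C}^l$, with $d'$ independent of $j$, and makes the torus stationary. Fix $j>d'$ and let $\rho\to0$. Since $\kappa^\sigma dA=\rho^{1-\sigma}(W_0+o(1))\,dt\,d\theta$, we have $\mathfrak{m}_{\Sigma_\rho}\rightharpoonup\mathfrak{m}_\gamma$. A diagonal argument finishes the proof.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Fix a $g$-stationary striped torus $(\Sigma,\Phi)$. Let $k\in\mathbb{N}$ and $\varepsilon:=1/k$. Given an admissible metric near $g$, we write the points near $\Sigma$ as $\exp_zY$, with $z\in\Sigma$ and $Y\in\nu_z$, and we set $y:=k\kappa(z)Y$. Both $\exp$ and $\kappa$ refer to the given metric. As $U$ is radial in $y$, the expression $U(x,y)$ makes sense for $y\in\nu_z$.

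\begin{proposition}\label{prop:approx}
For every $n\in\mathbb{N}$ there exist admissible metrics $g_k\to g$ in $\mathcal{C}^\infty$ and functions $\bar u_k\in\mathcal{C}^2(M)$ such that, for large $k$ and in the coordinates given by $g_k$,
\begin{enumerate}
\item[(i)] $|L_{g_k}\bar u_k-cf(\bar u_k)|\leq Ck^{-n}$ on $M$;
\item[(ii)] $\bar u_k$ is supported in $\{|y|\leq C\log k\}$, and $|\bar u_k|\leq Ck^\alpha e^{-|y|/2}$;
\item[(iii)] $\bar u_k=a^{-1/2}(k\kappa)^\alpha U_k(z,k\Phi(z),y)$, where $U_k(z,x,y)$ is $2\pi$-periodic in $x$, and $U_k\to U$ in $\mathcal{C}^1_{loc}$ and in $\mathcal{C}^\infty_{loc}(\{\cos x\neq0\})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We now let the elements of $\mathcal{W}_i$ depend smoothly on $z\in\Sigma$, and require \eqref{class} for all derivatives in $(z,y)$, taken in local orthonormal frames of $\nu$. Lemma \ref{lem:linear} remains true, because $\mathcal{L}$ is $O(N)$-invariant and independent of $z$. Let $\mathcal{X}$ be the space of smooth functions $X(z,y)$ which, together with all their derivatives, are $O(e^{\delta|y|})$ for every $\delta>0$.

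\textsc{Step 1.} \emph{The ansatz.} Consider finite sums
\[
g_k=g+\sum_{j\geq1}\varepsilon^jh_j,\qquad V=U+\sum_{j\geq1}\varepsilon^jV_j,\qquad X=\sum_{j\geq1}\varepsilon^{j-1}X_j,
\]
where $h_j$ is admissible, $X_j\in\mathcal{X}$, and $V_j\in\mathcal{W}_2$ vanishes where $\cos x=0$. For $\tau\in\R/2\pi\Z$ set
\begin{equation}
v^\tau(\exp_zY):=(k\kappa)^\alpha\,V(z,x,y),\qquad x=k\Phi(z)+\tau+\varepsilon X(z,y). \label{vtau}
\end{equation}
The role of $X$ is to keep the nodal set at $\cos x=0$. By the chain rule,
\[
\Delta_{g_k}v^\tau+b_{g_k}v^\tau-f(v^\tau)=(k\kappa)^{\alpha+2}\mathcal{R}(z,x,y),\qquad\mathcal{R}=\mathcal{D}V-f(V).
\]
Here $\mathcal{D}$ is a second order operator in $(z,x,y)$ whose coefficients do not depend on $x$ or $\tau$. They are polynomials in $\varepsilon$, $y$ and the derivatives of $X$, with coefficients which are smooth functions of $(\varepsilon,z,\varepsilon y)$. At $\varepsilon=0$ we have $\mathcal{D}=-\partial_x^2-\Delta_y$, and this is so for every admissible metric.

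Expand these coefficients and $f(V)=f(U)(1+\sum\varepsilon^jV_j/U)^{p-1}$ in powers of $\varepsilon$. By Lemma \ref{lem:linear}(a), we get a formal series $\mathcal{R}\sim\sum_{j\geq1}\varepsilon^jR_j$ with $R_j\in\mathcal{W}_0$.

This series is asymptotic in the following sense. Fix $i\in\mathbb{N}$, set $r_k:=2(i+1)\log k$, and multiply $V$ by $\chi(|y|-r_k)$, where $\chi$ is smooth, $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. The resulting function $v^\tau$ is defined on all of $M$, and
\begin{equation}
\mathcal{R}=\sum_{j=1}^i\varepsilon^jR_j+O(\varepsilon^{i+1})\qquad\text{uniformly in }\{|y|\leq r_k+1\}. \label{asym}
\end{equation}
Indeed, if $\delta$ is small, then $|V/U-1|\leq C\varepsilon e^{\delta|y|}\leq\frac12$ for $|y|\leq r_k$, and the Taylor remainders there are $O(\varepsilon^{i+1}e^{(C\delta-1)|y|})$. For $|y|\geq r_k$ all terms are $O(e^{-r_k/2})=O(\varepsilon^{i+1})$.

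Let $\mathfrak{r}(g')\in\mathcal{W}_0$ be the coefficient $R_1$ which corresponds to $V=U$, $X=0$ and a fixed admissible metric $g'$. The function $X_j$ first appears in $R_j$, through the term $-2\nabla_yX_j\cdot\nabla_yU_x-(\Delta_yX_j)U_x=\mathcal{L}(X_jU_x)$. The term of order zero does not depend on the metric, so $h_{j-1}$ also first appears in $R_j$. Hence,
\begin{equation}
\begin{aligned}
R_1&=\mathcal{L}(V_1+X_1U_x)+\mathfrak{r}(g),\\
R_j&=\mathcal{L}(V_j+X_jU_x)+D\mathfrak{r}(g)h_{j-1}+\tilde R_j\qquad(j\geq2),
\end{aligned}\label{rec}
\end{equation}
where $\tilde R_j\in\mathcal{W}_0$ depends only on $V_i$, $X_i$ and $h_{i-1}$ with $i<j$.

\textsc{Step 2.} \emph{The obstructions.} Write $\langle\cdot\rangle$ for the mean in $x$ of the integral over $y\in\nu_z$. For $R\in\mathcal{W}_0$ define, with $\kappa$ and $dA$ taken in the metric $g'$,
\[
\Pi_{g'}R:=\big(\kappa^\sigma\langle RU_x\rangle\,dA,\ -\kappa^{\sigma+1}\langle R\,\nabla_yU\rangle\big).
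\]
By Lemma \ref{lem:linear}(b), $\mathcal{L}\psi=R$ is solvable in $\mathcal{W}_2$ if $\Pi_gR=0$. We claim that
\begin{equation}
\Pi_{g'}\mathfrak{r}(g')=e_0\,(T_{g'},K_{g'}),\qquad e_0:=\Big(\frac12-\frac1p\Big)\langle|U|^p\rangle>0. \label{whitham}
\end{equation}

To see this, consider the functional
\[
J_{g'}(v):=\int_M\Big(\frac12|\nabla v|^2+\frac12b_{g'}v^2-\frac1p|v|^p\Big)dV_{g'}.
\]
Take a variation $(\Sigma_t,\Phi_t)$ with velocity $(\delta Y,\delta\Phi)$. Let $v^\tau_t$ be given by \eqref{vtau} for this torus and the metric $g'$, with $V=U$ and $X=0$. We cut it off at a fixed distance from $\Sigma$, which causes exponentially small errors. Let $I(t)$ be the mean of $J_{g'}(v^\tau_t)$ over $\tau$. The mean over $\tau$ is a mean over $x$, so writing $I(t)$ as an integral in $(z,x,y)$ we find
\[
k^{-\sigma}I(t)=e_0\,\mathcal{A}_{g'}(\Sigma_t,\Phi_t)+O(\varepsilon)\qquad\text{in }\mathcal{C}^1\text{ with respect to }t.
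\]
On the other hand, at $t=0$,
\[
\partial_tv^\tau_t=k(k\kappa)^\alpha\big(U_x\,\delta\Phi-\kappa\,\nabla_yU\cdot\delta Y+O(\varepsilon e^{-|y|/2})\big),
\]
and $\mathcal{R}=\varepsilon\mathfrak{r}(g')+O(\varepsilon^2e^{-|y|/2})$. As $I'(0)$ is the mean of $J'_{g'}(v_0^\tau)\partial_tv^\tau_t$, we get
\[
k^{-\sigma}I'(0)=\int_\Sigma\kappa^\sigma\big\langle\mathfrak{r}(g')\,(U_x\,\delta\Phi-\kappa\,\nabla_yU\cdot\delta Y)\big\rangle\,dA+O(\varepsilon).
\]
Comparing with \eqref{firstvar} yields \eqref{whitham}.

Since $(\Sigma,\Phi)$ is $g$-stationary, $\langle\mathfrak{r}(g)U_x\rangle$ and $\langle\mathfrak{r}(g)\nabla_yU\rangle$ vanish. So the dependence of $\Pi_{g'}$ on $g'$ does not contribute when we differentiate \eqref{whitham} at $g$. By Lemma \ref{lem:control}, the image of $h\mapsto\Pi_g(D\mathfrak{r}(g)h)$ consists of all pairs $(T,K)$ with $\int_\Sigma T=0$.

\textsc{Step 3.} \emph{The induction.} Every $\psi\in\mathcal{W}_2$ can be written as $V_j+X_jU_x$, with $V_j$ and $X_j$ as in Step 1. It suffices to take $X_j:=(\psi/U_x)|_{x=\pi/2}$, which lies in $\mathcal{X}$ by \eqref{decay}. As $\Pi_g\mathfrak{r}(g)=0$, we can therefore arrange that $R_1=0$.

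Let $j\geq2$ and assume that $R_1=\dots=R_{j-1}=0$. For the moment, set all further coefficients equal to zero, so that $R_j=\tilde R_j$, and cut off as in \eqref{asym} with $i=j$. The function $\tau\mapsto J_{g_k}(v^\tau)$ is periodic. Hence,
\[
0=\frac{k^{-\sigma}}{2\pi}\int_0^{2\pi}J'_{g_k}(v^\tau)\,\partial_\tau v^\tau\,d\tau=\varepsilon^j\int_\Sigma\kappa^\sigma\langle\tilde R_jU_x\rangle\,dA+o(\varepsilon^j).
\]
So the first component of $\Pi_g\tilde R_j$ has integral zero. By Step 2, there is an admissible $h_{j-1}$ with $\Pi_g(D\mathfrak{r}(g)h_{j-1}+\tilde R_j)=0$. Then \eqref{rec} and Lemma \ref{lem:linear}(b) provide $V_j$ and $X_j$ for which $R_j=0$.

We stop at an order $i\geq n+\alpha+2$, cut off as in \eqref{asym}, and set $\bar u_k:=a^{-1/2}v^0$. Property (i) follows from \eqref{normal} and \eqref{asym}. Properties (ii) and (iii) are clear from \eqref{vtau}.
\end{proof}

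\section{Exact and nondegenerate solutions}\label{sec:exact}

The next lemma transfers an error from the equation to the metric. Where $du\neq0$, we split $g=g^\parallel+g^\perp$, with $g^\parallel:=du^2/|du|_g^2$.

\begin{lemma}\label{lem:absorb}
Let $u\in\mathcal{C}^2(M)$, and let $\mathcal{B}$ be an open set in which $u$ is smooth, $u\neq0$, $du\neq0$ and $cf(u)\neq bu$. Assume that $S:=L_gu-cf(u)$ has compact support in $\mathcal{B}$, and that $A:=1+S/(cf(u)-bu)>0$ in $\mathcal{B}$. Then $u$ solves $(\wp_{g'})$, where
\[
g':=A\,g^\parallel+A^{1/(m-1)}g^\perp\ \text{ in }\mathcal{B},\qquad g':=g\ \text{ elsewhere}.
\]
\end{lemma}

\begin{proof}
In $\mathcal{B}$ we have $dV_{g'}=A\,dV_g$ and $\nabla_{g'}u=A^{-1}\nabla_gu$. Therefore, $-\dv_{g'}(a\nabla_{g'}u)=-A^{-1}\dv_g(a\nabla_gu)=cf(u)-bu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sol}]
Fix $n$ with $n>2(l+m)$ and $\mu(n-2m)>2m+2$. Let $g_k$ and $\bar u_k$ be given by Proposition \ref{prop:approx}. We shall add a damping term which makes the linearized operator coercive, and which is supported where Lemma \ref{lem:absorb} applies.

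By Proposition \ref{prop:slab}, the open set $\mathcal{G}:=\{U\neq0,\ \nabla U\neq0\}$ has full measure in $(\R/\pi\Z)\times\R^N$. Given $R>2$ and $\varrho>0$, choose $\chi\in\mathcal{C}_c^\infty(\mathcal{G})$, radial in $y$, such that $0\leq\chi\leq1$ and $\{\chi<1,\ |y|\leq R\}$ has measure less than $\varrho$. Set $\chi_k(\exp_zY):=\chi(k\Phi(z),y)$.

\textsc{Step 1.} \emph{Coercivity.} Let $w_k:=k^2e^{-(p-2)|y|/2}$ in a tubular neighborhood of $\Sigma$ of fixed radius, and $w_k:=0$ outside it. By (ii), $cf'(\bar u_k)\leq C_0w_k$. For $\varphi\in H^1(M)$ set $I:=\int w_k\varphi^2$ and $D:=\int|\nabla\varphi|^2$. We split $I$ into three parts.

Along each normal ray, parametrized by $r=|y|$, we have
\[
\varphi(r)^2\leq2\int_1^2\varphi^2\,dr'+2r\int_1^r\varphi_r^2\,dr'\qquad\text{for }r\geq2.
\]
Multiplying by $w_kr^{N-1}$ and integrating, we see that $\{|y|>R\}$ contributes at most $\delta_R(D+I)$, where $\delta_R\to0$ as $R\to\infty$, uniformly in $k$.

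Cover $\{|y|\leq R\}$ by balls of radius $1/k$ with bounded overlap. On each of them $w_k$ is comparable to a constant, and $\{\chi_k<1,\ |y|\leq R\}$ occupies at most a fraction $C\varrho$ of the volume. By the inequalities of H\"older and Sobolev, this set contributes at most $C\varrho^{2/m}(D+I)$.

The remaining set contributes at most $k^2\int\chi_k\varphi^2$. So, for any $\eta>0$, we may fix $R$ and $\varrho$ such that $I\leq\eta D+2k^2\int\chi_k\varphi^2$ for all large $k$. The operators $L_{g_k}$ are uniformly coercive. Taking $\eta$ small, we conclude that
\[
\mathcal{L}_k:=L_{g_k}-cf'(\bar u_k)+2C_0k^2\chi_k
\]
is coercive on $H^1(M)$, uniformly in $k$. Its potential is $O(k^2)$. So at most $m$ steps of elliptic bootstrap give $|\mathcal{L}_k^{-1}h|_\infty\leq Ck^{2m}|h|_\infty$.

\textsc{Step 2.} \emph{The damped equation.} For $|\varphi|\leq1$ we have $|f'(\bar u_k+\varphi)-f'(\bar u_k)|\leq Ck^2|\varphi|^\mu$. By (i) and the choice of $n$, the map
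\[
\varphi\mapsto\mathcal{L}_k^{-1}\big(cf(\bar u_k+\varphi)-cf'(\bar u_k)\varphi-L_{g_k}\bar u_k\big)
\]
is, for large $k$, a contraction of a ball of radius $Ck^{2m-n}$ in $\mathcal{C}^0(M)$. Let $\varphi_k$ be its fixed point. Then $u_k:=\bar u_k+\varphi_k$ belongs to $\mathcal{C}^2(M)$, and
\[
L_{g_k}u_k-cf(u_k)=S_k:=-2C_0k^2\chi_k\varphi_k.
\]

\textsc{Step 3.} \emph{Removal of the damping.} Let $\mathcal{B}_k\subset M$ correspond to a fixed, relatively compact, open neighborhood of $\operatorname{supp}\chi$ in $\mathcal{G}$, radial in $y$. Near $\mathcal{B}_k$ we have $|u_k|\geq C^{-1}k^\alpha$ by (iii), so only values where $f$ is smooth are involved. Interior estimates at scale $1/k$ give $|\nabla^iu_k|+|\nabla^i\bar u_k|\leq C_ik^{\alpha+i}$ there, for all $i$. By interpolation,
\[
|\nabla^i\varphi_k|\leq C_ik^{i+(\alpha+2m-n)/2}\qquad\text{in }\mathcal{B}_k.
\]
Using (iii) again, we get $|du_k|\geq C^{-1}k^{\alpha+1}$ and $|cf(u_k)-bu_k|\geq C^{-1}k^{\alpha+2}$ in $\mathcal{B}_k$. Thus Lemma \ref{lem:absorb} applies. It gives a smooth metric $g'_k$ for which $u_k$ is a solution, and
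\[
\|g'_k-g_k\|_{\mathcal{C}^l}\leq Ck^{l+m-n/2}\to0.
\]
Finally, $\varphi_k\to0$ uniformly. So (ii) and (iii) imply that $\max u_k\to\infty$, $\min u_k\to-\infty$ and $k^{-\sigma}c|u_k|^pdV_{g_k'}\rightharpoonup\langle|U|^p\rangle\,\kappa^\sigma dA_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
Let $\mathcal{B}$ be a small neighborhood of the given point. By Lemma \ref{lem:absorb}, any small smooth change of $u$ with compact support in $\mathcal{B}$ produces a solution for a nearby metric. After such a change, and after shrinking $\mathcal{B}$, we may assume that either $b/c$ is constant in $\mathcal{B}$, or $d(b/c)\wedge du\neq0$ in $\overline{\mathcal{B}}$. We may also assume that $\mathcal{B}$ is a coordinate box whose first coordinate is $u$. Then the span of $b$ and $c$ has the same dimension on all level sets $Z_s:=\mathcal{B}\cap\{u=s\}$. Further small changes preserve these properties.

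\textsc{Step 1.} \emph{We may assume that no nonzero element $\varphi$ of the kernel of $L_g-cf'(u)$ satisfies $d\varphi\wedge du=0$ in $\mathcal{B}$.} Set $\Theta:=a|du|^2_g$ and fix a level $Z_{s_*}$. Replace $u$ by $u+t(u-s_*)^2\eta$, with $\eta\in\mathcal{C}^\infty_c(\mathcal{B})$, and apply Lemma \ref{lem:absorb}. On $Z_{s_*}$, this replaces $\Theta$ by
\[
\Theta\Big(1-\frac{2t\eta\,\Theta}{cf(u)-bu}\Big)^{-1}.
\]
As $\eta$ is arbitrary, we may assume that $\Theta$ is not a linear combination of $b$ and $c$ on $Z_{s_*}$. The same is then true on $Z_s$, for all $s$ in an interval around $s_*$.

If $\varphi$ lies in the kernel and $d\varphi\wedge du=0$ in $\mathcal{B}$, then $\varphi=F(u)$ there, and
\[
F''\Theta=c\,(F'f-f'F)+b\,(F-uF').
\]
Hence $F''=0$ on that interval, say $F(u)=F_1u+F_0$. The equation becomes
\[
(2-p)F_1u^{p-1}+F_0\big(b/c-(p-1)u^{p-2}\big)=0.
\]
In either of our two cases this forces $F_0=F_1=0$. So $\varphi$ vanishes on an open set, and $\varphi\equiv0$ by unique continuation.

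\textsc{Step 2.} \emph{Reduction of the kernel.} Let $\varphi\neq0$ lie in the kernel. By Step 1, the component $w$ of $\nabla\varphi$ along $\ker du$ is nonzero in some ball contained in $\mathcal{B}$. Take a nontrivial cut-off function $\eta\geq0$ in this ball. Consider the traceless endomorphism
\[
H:=\eta\Big(\frac{w\otimes w}{|w|^2}-\frac{\mathrm{Id}}{m-1}\Big)
\]
of $\ker du$, and set $g_t:=g^\parallel+g^\perp(e^{-tH}\cdot,\cdot)$. The volume element and the gradient of $u$ do not depend on $t$. So $u$ solves $(\wp_{g_t})$ and $\Theta$ is unchanged. In particular, the conclusion of Step 1 still holds.

The derivative at $t=0$ of the quadratic form of $L_{g_t}-cf'(u)$, evaluated at $\varphi$, is $\frac{m-2}{m-1}\int a\eta|w|^2dV_g>0$. By the Lyapunov--Schmidt reduction, the kernel for $g_t$ is isomorphic to that of a matrix $tQ+O(t^2)$ which acts on the original kernel, with $Q\neq0$. So its dimension is strictly smaller for small $t\neq0$. After finitely many such changes, all of them arbitrarily small, the solution is nondegenerate.
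\end{proof}

\end{document}
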